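\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,bbm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbbm 1_{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
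\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\title{Bulk universality for Erd\H{o}s--R\'enyi graphs\\ down to constant average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the adjacency matrix of the Erd\H{o}s--R\'enyi graph with $N$ vertices and average degree $d$. We prove that its local eigenvalue statistics at Lebesgue-typical bulk energies converge to those of the GOE, both when $d$ is a large constant and when $d\to\infty$ at any rate. At a prescribed bulk energy $E\neq0$ the same holds for $d\geq C\sqrt{\log N}$, which is sharp up to the constant, and at $E=0$ it holds exactly when $d-\log N\to\infty$. We also prove optimal delocalization of the bulk eigenvectors for $d\geq(1+\eps)\log N$. Universality and optimal delocalization were previously known for $d$ above $(\log N)^2$. The proofs rest on a local law for truncated resolvent entries, valid for bounded $d$ down to the scale of the eigenvalue spacing, and on a derivation of the loop equations from a single vertex of large degree.
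\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When a disordered quantum system conducts, its eigenvectors are expected to spread over the whole system, and its eigenvalues to repel like those of the Gaussian Orthogonal Ensemble (GOE). A basic test of this picture is a particle hopping on the Erd\H{o}s--R\'enyi graph $\mathbb G(N,p)$. Here the disorder grows as the average degree $d=Np$ decreases. Henheik and Knowles \cite{HK} recently proved both features in the bulk of the spectrum for $d$ above $(\log N)^2$.

For smaller $d$ the picture has to be qualified. Below $d=\log N$ the graph has isolated vertices. For bounded $d$, finite trees carry a positive fraction of all eigenvectors, and their eigenvalues become dense in $\R$ \cite{Sal}. Mirlin and Fyodorov \cite{MF} predicted that GOE statistics nevertheless survive in sparse random matrices of large constant connectivity. We prove this for $\mathbb G(N,p)$ at typical energies, and we locate the thresholds for two stronger statements.
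\begin{description}
\item[1. Universality at typical energies] holds for every large constant $d$, and whenever $d\to\infty$.
\item[2. Universality at a prescribed energy] holds down to $d\asymp\sqrt{\log N}$ for $E\neq0$, and down to the connectivity threshold for $E=0$.
\item[3. Optimal delocalization] of all bulk eigenvectors holds for $d\geq(1+\eps)\log N$.
\end{description}

\subsection*{Notations}
Limits refer to $N\to\infty$, and $N$ is always large. Constants $c,C>0$ may depend on fixed parameters such as $\kappa$, but not on $N$ or, before Section \ref{sec:fixed}, on $d$. We write $\bm 1=(1,\dots,1)^T$, $\bm e_x$ for the standard basis vectors, $\ang M=N^{-1}\tr M$, and $x\sim y$ for adjacent vertices. The upper half-plane is $\HH$. A \emph{Nevanlinna function} is an analytic map $\HH\to\HH\cup\R$, and its \emph{measure} is the one in its Herglotz representation.

\subsection{Results}
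Let $A$ be the adjacency matrix of $\mathbb G(N,p)$, with $p\leq1/2$. For fixed $\kappa\in(0,1)$ set
\[
d=Np,\qquad \theta=\frac1{\sqrt{Np(1-p)}},\qquad H=\theta A,\qquad \II=[-2+\kappa,2-\kappa].
\]
The eigenvalue process at the energy $E$ is
\[
\mu^E=\sum_{\lambda\in\spec(H)}\delta_{N\pi\rho_E(\lambda-E)},
\]
with multiplicities. Here $\rho_E=\sqrt{4-E^2}/2\pi$, except in the case of fixed $d$ in Theorem \ref{thm:typical}. In that case the empirical eigenvalue distribution of $H$ has a limit depending on $d$ \cite{BL}, and $\rho_E$ is the density of its absolutely continuous part. We shall see that it is bounded below on $\II$. Point processes carry the vague topology, and $\Sine$ is the bulk limit of the GOE, with intensity $1/\pi$.

\begin{theorem}[GOE statistics at typical energies]\label{thm:typical}
For every $\kappa$ there is a constant $d_0$ with the following property. Suppose that $d\geq d_0$ is fixed, or that $d\to\infty$. Then for every bounded continuous function $F$ of a point configuration,
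\begin{equation}\label{typical}
\int_{\II}\bigl|\E F(\mu^E)-\E F(\Sine)\bigr|\,\dd E\longrightarrow0 .
\end{equation}
\end{theorem}

The absolute value is inside the integral, so \eqref{typical} is a fixed-energy statement outside a set of energies of vanishing measure. The next theorem says when no exceptional set is needed.

\begin{theorem}[GOE statistics at a prescribed energy]\label{thm:fixedE}
Fix $E\in(-2,2)$.
\begin{enumerate}[label=(\roman*)]
\item Let $E\neq0$. There is a constant $C$ such that $\mu^E\to\Sine$ in law whenever $d\geq C\sqrt{\log N}$. For every $0<c<1/|E|$ this fails for some sequence $d\sim c\sqrt{\log N}$.
\item Let $E=0$. Then $\mu^E\to\Sine$ in law if and only if $d-\log N\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimal delocalization]\label{thm:deloc}
For fixed $\kappa,D>0$ there is a constant $C$ with the following property. Let $d\geq\kappa\log N$, let $\Xi$ be the event that all degrees are at least $\kappa d$, and let $\bm v\perp\bm 1$ be a deterministic unit vector. Then on $\Xi$, outside an event of probability $N^{-D}$, every normalized eigenvector $\bm u$ of $H$ with eigenvalue in $\II$ satisfies
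\[
\|\bm u\|_\infty^2+\ang{\bm v,\bm u}^2\leq\frac{C\log N}N .
\]
\end{theorem}

By the Chernoff bound, for small $\kappa$ we have $\P(\Xi)\to1$ if $d\geq(1+\eps)\log N$, and $\P(\Xi)\geq1-N^{-D}$ if $d\geq C\log N$. For $d\leq(1-\eps)\log N$ isolated vertices give eigenvectors with $\|\bm u\|_\infty=1$, so the threshold $\log N$ is sharp.

\begin{remark}[Extended states at constant degree]
In the setting of Theorem \ref{thm:typical}, let $E$ be uniform on $\II$, let $L$ be fixed, and let $M_N\to\infty$ arbitrarily slowly. The proof shows that the eigenvectors with eigenvalue within $L/N$ of $E$ satisfy $\sum_xu_x^2\ind{Nu_x^2>M_N}\to0$ in probability; see the derivation of \eqref{lindeberg}.
\end{remark}

\begin{remark}[What is not proved]
For fixed $d$ we do not obtain convergence at a prescribed energy, and we do not determine $d_0$. The two constants in Theorem \ref{thm:fixedE}(i) do not match. Theorem \ref{thm:deloc} does not cover the direction $\bm v=\bm 1/\sqrt N$, which is treated in \cite{HK} for $d\geq C(\log N)^2$.
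\end{remark}

\subsection{Background}
Bulk universality for $\mathbb G(N,p)$ was proved for $d\gg N^{2/3}$ in \cite{EKYY1,EKYY2} and for $d\geq N^\eps$ in \cite{HLY}. Bourgade and Huang \cite{BH} then showed that $\Sine$ is characterized by its loop equations. Using this, Henheik and Knowles \cite{HK} reached $(\log N)^{2+\kappa}\leq d\leq N^{1-\kappa}$. We rely on the same characterization.

For random regular graphs of fixed degree, bulk universality was recently proved in \cite{OA1,HHW}, and with weak diagonal disorder in \cite{OA2}. The proof in \cite{HHW} also derives the loop equations from a limiting process with Gaussian eigenvector marks. It uses switchings, the local law for regular graphs, and the entropy method of \cite{BS}. We know of no such local law for $\mathbb G(N,p)$ with bounded $d$, where a positive fraction of the resolvent entries $G_{xx}$ can be very large. Its local limit, the Poisson Galton--Watson tree, has absolutely continuous spectrum for large $d$ \cite{AB}.

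Delocalization in the form $\|\bm u\|_\infty^2\leq N^{-1+\eps}$ holds for $d\geq C\log N$ \cite{HKM}, and in the bulk away from zero for $d\geq C\sqrt{\log N}$ \cite{ADK}. The role of the scale $\sqrt{\log N}$ was identified in \cite{ADK}. The optimal bound $C\log N/N$ is known for Wigner matrices (see \cite{BeL}) and for $C(\log N)^2\leq d\leq N^{1-\kappa}$ \cite{HK}. Whether it persists down to the scale $\log N$ was left open in \cite{HK}.

\subsection{Overview of the proof}
The local law (Section \ref{sec:ll}) tolerates large resolvent entries. By positivity, $G_{xx}$ is bounded as soon as enough neighbours of $x$ are typical, whatever the other neighbours do. Large entries therefore have frequency about $\ee^{-cd}\ll1/d$, and a truncated average of the $G_{xx}$ satisfies a closed inequality. Lower bounds on quadratic forms were used for Wigner matrices in \cite{ESY}, and nonlinear averages of resolvent entries for heavy-tailed matrices in \cite{BG}. Our small ball estimate follows the Fourier method of \cite{Hal}, and our concentration argument is in the spirit of \cite{Ch}. A sharper small ball estimate gives Theorem \ref{thm:deloc} (Section \ref{sec:deloc}).

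For the eigenvalue statistics we remove one vertex. If its degree is large, the overlaps of its row with the eigenvectors of the minor are Gaussian, by the central limit theorem. Putting the vertex back is then one step of the bead process of \cite{NV}. Gaussian integration by parts in this step yields the loop equations (Section \ref{sec:loop}). For $d\to\infty$ any vertex will do, and the main task is to show that no localized eigenvector lies near $E$ (Section \ref{sec:div}).

For fixed $d$ the key observation is that vertices of any given degree $k$ have positive density. Conditioning one vertex to have degree $k$ therefore leaves the spectral statistics unchanged, even if $k\to\infty$ slowly. This restores the central limit theorem. In return we must show that nearby eigenvectors put equal mass on the vertices of degree $k$, a form of quantum ergodicity (compare \cite{AS}). We deduce it from a uniqueness property of the tree recursion at real energies (Section \ref{sec:fixed}). Equality cases of convexity inequalities were used for tree recursions in \cite{ASW}.

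\section{Local law}\label{sec:ll}

Unless stated otherwise, $z=E+\ii\eta$ with $E\in\II$, and $K=N\eta$. Let $G=(H-z)^{-1}$, and let $m=-1/(z+m)$ be the Stieltjes transform of the semicircle law. We have $|m|\leq1$ and $|1-m^2|\geq c$. Fix $c_0>0$ such that $\im m\geq2c_0$ for $\eta\leq1$.

Let $\bm h$ be the first column of $H$. Let $H^{(1)}$ be the minor without the vertex $1$, and $G^{(1)}$ its resolvent, bordered by zeros. If $S$ is a function of $G$, then $S^{(1)}$ is the same function of $G^{(1)}$. We write $\P_1,\E_1$ for conditioning on $H^{(1)}$. The Schur complement formula gives
\begin{equation}\label{schur}
-\frac1{G_{11}}=z+\bm h^TG^{(1)}\bm h,\qquad G_{y1}=-G_{11}(G^{(1)}\bm h)_y\ \ (y\neq1),\qquad G_{xy}-G^{(1)}_{xy}=\frac{G_{x1}G_{1y}}{G_{11}} .
\end{equation}
With the Ward identity $\sum_y|G_{xy}|^2=\im G_{xx}/\eta$, this implies
\begin{equation}\label{stable}
\frac1N\sum_x|G_{xx}-G^{(1)}_{xx}|\leq\frac1K .
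\end{equation}
Every Nevanlinna function satisfies
\begin{equation}\label{harnack}
|f'(z)|\leq\im f(z)/\im z .
\end{equation}
Hence $|f|$ and $\im f$ change by a factor at most $t$ when $\eta$ is multiplied by $t\geq1$, and by a factor at most $\ee$ when $E$ moves by at most $\eta$.

Define
\[
\Theta(z)=\frac1N\sum_x\min\{|G_{xx}(z)-m(z)|,d\},\qquad \Psi=d^{-1/2}+K^{-1/2}.
\]

\begin{theorem}[Local law]\label{thm:ll}
There are constants $c,C$, depending only on $\kappa$, such that for $E\in\II$, $\eta>0$ and $C\Psi\leq\eps\leq c$,
\[
\P\Bigl(\sup_{\eta'\geq\eta}\Theta(E+\ii\eta')>\eps\Bigr)\leq C\ee^{-c\eps N\eta}.
\]
\end{theorem}

From now on $d$ exceeds a large constant. We start with the small ball estimate.

\begin{lemma}\label{lem:ball}
Let $B$ be a real symmetric matrix of size at most $N$, with $0\leq B\leq1/\eta$ and $B_{yy}\geq c_0$ for at least $N/2$ indices $y$. Let $\bm v=\bm b+\theta\sum_x\phi_x\bm a_x$, where $\bm b$ is a deterministic real vector, $\bm\phi$ is a deterministic unit vector, and the vectors $\bm a_x$ have jointly independent $\mathrm{Bernoulli}(p)$ entries. Then, for a constant $c_1\in(0,1)$,
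\[
\P(\bm v^TB\bm v\leq c_1)\leq2\ee^{-c_1\ell},\qquad \ell=\min\{d/\|\bm\phi\|_\infty^2,K\}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Let $\bm\omega$ be a centred Gaussian vector with covariance $B$. Since $|1-p+p\ee^{\ii t}|^2=1-2p(1-p)(1-\cos t)$,
\[
\E\ee^{-\ell\bm v^TB\bm v/2}=\E\ee^{\ii\sqrt\ell\ang{\bm\omega,\bm v}}\leq\E\ee^{-F},\qquad F=p(1-p)\sum_{x,y}\bigl(1-\cos(\sqrt\ell\,\theta\phi_x\omega_y)\bigr).
\]
As $\ell\theta^2\phi_x^2\leq2$, we have $\E F=p(1-p)\sum_{x,y}(1-\ee^{-\ell\theta^2\phi_x^2B_{yy}/2})\geq c\ell$. Write $1-\cos t=2\sin^2(t/2)$ and $\bm\omega=B^{1/2}\bm\omega_0$ with $\bm\omega_0$ standard. Then $\sqrt F$ is a Lipschitz function of $\bm\omega_0$ with constant $\sqrt{\ell/2K}\leq1$. Gaussian concentration gives $\P(F\leq c\ell)\leq\ee^{-c\ell}$ for a smaller $c$. So $\E\ee^{-F}\leq2\ee^{-c\ell}$, and Markov's inequality concludes.
\end{proof}

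Put $\Gamma=1/c_1$. Then
\begin{equation}\label{ball}
\Theta^{(1)}(z)\leq c_0/4\quad\Longrightarrow\quad\P_1(|G_{11}(z)|>\Gamma)\leq2\ee^{-c_1\min\{d,K\}} .
\end{equation}
This is trivial for $\eta>1$. For $\eta\leq1$, at least $3N/4$ diagonal entries of $B=\im G^{(1)}$ are at least $c_0$, and $|G_{11}|\leq1/\bm h^TB\bm h$. Because $\bm b$ is arbitrary in Lemma \ref{lem:ball}, \eqref{ball} remains true if we centre $\bm h$, or condition on the presence of one or two given edges at the vertex $1$.

\begin{proof}[Proof of Theorem \ref{thm:ll}]
Subtracting $\theta p\bm 1\bm 1^T$ from $H$ changes $G$ by a matrix of rank one and norm at most $2/\eta$, and hence $\Theta$ by at most $2/K$. In this proof we work with the centred matrix. Thus $h_y=\theta(A_{y1}-p)$, and the first identity of \eqref{schur} has the additional term $\theta p\leq\Psi$.

Let $\Delta_x=G_{xx}-m$. Let $T_x$ be the point nearest to $\Delta_x$ in the disc $\{|\zeta|\leq\Gamma+1\}$, and let $R_x=\min\{|\Delta_x-T_x|,d\}$. Denote by $T$ and $R$ the averages of $T_x$ and $R_x$ over $x$. For a constant $L\geq1$ to be chosen, put
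\[
V_x=|T_x-m^2T|+LR_x,\qquad V=\frac1N\sum_xV_x,\qquad V_*=\sup_{\eta'\geq\eta}V(E+\ii\eta').
\]
Then $|1-m^2||T|\leq V$ and $R\leq V/L$, so that $\Theta\leq CV$ with $C$ independent of $L$. By \eqref{stable}, both $|V-V^{(1)}|$ and $|V_*-V_*^{(1)}|$ are at most $\delta=(L+2)/K$.

\emph{Step 1: contraction.} We claim that for suitable constants $L$ and $\eps_0$,
\begin{equation}\label{contract}
\E_1V_1\leq V^{(1)}/16+C\Psi\qquad\text{on }\{V_*^{(1)}\leq\eps_0\}.
\end{equation}
On this event \eqref{ball} applies at all heights $\eta'\geq\eta$. By \eqref{harnack}, $\P_1(|G_{11}|>t\Gamma)\leq2\ee^{-c_1\min\{d,tK\}}$ for $t\geq1$. Integrating gives $\E_1R_1\leq2d\ee^{-c_1d}+C\ee^{-c_1K}\leq C\Psi$.

Next, let $J=\{y:|G^{(1)}_{yy}|>2d\}$, so that $|J|\leq NR^{(1)}/d$. The vertex $1$ has a neighbour in $J$ with probability at most $R^{(1)}$. Otherwise $\bm h=\tilde{\bm h}+\bm b$, where $\tilde{\bm h}$ is the restriction of $\bm h$ to $J^c$ and $\bm b=-\theta p\sum_{y\in J}\bm e_y$. Since $\|\bm b\|^2\leq2/N$, we have $|\bm b^TG^{(1)}\bm b|\leq2/K$ and $\E_1|\tilde{\bm h}^TG^{(1)}\bm b|^2\leq2/K^2$. The off-diagonal part of $\tilde{\bm h}^TG^{(1)}\tilde{\bm h}$ has second moment at most
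\[
\frac2{N^2\eta}\sum_{y\notin J}\im G^{(1)}_{yy}\leq\frac{C(1+\Theta^{(1)})}K\leq\frac CK .
\]
In the diagonal part we split $G^{(1)}_{yy}=(m+T_y^{(1)})+(\Delta_y^{(1)}-T_y^{(1)})$. The first terms give a sum with mean $m+T^{(1)}+O(1/d)$ and variance $O(1/d)$. The second terms give a sum with first absolute moment at most $2R^{(1)}$. Thus $\zeta=\bm h^TG^{(1)}\bm h+\theta p-m$ satisfies
\[
\E_1\min\{1,|\zeta-T^{(1)}|\}\leq C(R^{(1)}+\Psi).
\]
Since $G_{11}=m/(1-m\zeta)$, we have $|T_1-m^2T^{(1)}|\leq C\min\{1,|\zeta-T^{(1)}|\}+C|T^{(1)}|^2$. Altogether
\[
\E_1V_1\leq C\bigl(V^{(1)}/L+(V^{(1)})^2+L\Psi\bigr)
\]
with $C$ independent of $L$. This proves \eqref{contract}.

\emph{Step 2: a forbidden region.} Let $C\Psi\leq\eps\leq\eps_0/3$ with $C$ large, and put $\Omega_j=\{V\geq\eps-j\delta,\ V_*\leq2\eps+j\delta\}$. Then $\Omega_j\subset\Omega_{j+1}^{(1)}\subset\Omega_{j+2}$. If $(j+1)\delta\leq\eps/2$, permutation symmetry and \eqref{contract} give
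\[
\frac\eps2\P(\Omega_j)\leq\E[V\ind{\Omega_j}]=\E[V_1\ind{\Omega_j}]\leq\E\bigl[\ind{\Omega^{(1)}_{j+1}}\E_1V_1\bigr]\leq\frac\eps4\P(\Omega_{j+2}).
\]
By iteration, $\P(V\geq\eps,\ V_*\leq2\eps)\leq2\ee^{-c\eps K}$.

\emph{Step 3: continuity.} By \eqref{harnack}, $|\eta\partial_\eta\Delta_x|\leq|\Delta_x|+2$. Hence $|\eta\partial_\eta T_x|\leq C$ and $|\eta\partial_\eta R_x|\leq C+R_x$, so that $|\eta\partial_\eta V|\leq C(1+V)$ for almost every $\eta$. Also $V\to0$ as $\eta\to\infty$. Suppose that $V_*>2\eps$, and consider the largest height at which $V=2\eps$. At the next point of the grid $\eta_j=\eta\ee^{c\eps j}$, $j\geq0$, we have $V\geq\eps$ and $V_*\leq2\eps$. Since $\eps^2K\geq1$, Step 2 yields
\[
\P(V_*>2\eps)\leq\sum_{j\geq0}2\ee^{-c\eps K(1+c\eps j)}\leq C\ee^{-c\eps K}.
\]
The theorem follows from $\Theta\leq CV$.
\end{proof}

Combining Theorem \ref{thm:ll} with \eqref{stable}--\eqref{ball} gives
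\begin{equation}\label{tail}
\P(|G_{11}(z)|>t\Gamma)\leq C\ee^{-c\min\{d,tK\}}\qquad(t\geq1).
\end{equation}

\section{Optimal delocalization: Proof of Theorem \ref{thm:deloc}}\label{sec:deloc}

In this section $d\geq\kappa\log N$. For a set $I$ of vertices, let $G^{(I)}$ be the resolvent of the minor $H^{(I)}$ without $I$, and put
\[
B=\im G^{(I)}(z),\qquad Y=H_{II^c}BH_{I^cI}.
\]

\begin{lemma}\label{lem:tilt}
For fixed $D$ there are constants $c_2\in(0,1)$ and $C_2$ such that for $\eta=C_2\log N/N$, $|I|\leq\frac12\kappa^2\log N$, and every unit vector $\bm\phi\in\R^I$,
\[
\P\Bigl(\bm\phi^TY\bm\phi\leq c_2,\ \min_{x\in I}\deg x\geq\kappa d\Bigr)\leq N^{-D}.
\]
\end{lemma}

\begin{proof}
Put $C_3=(D+1)/c_1$. We choose large constants $\lambda,t,1/\eps,C_2$, in this order. By Theorem \ref{thm:ll} and \eqref{stable}, $\Theta^{(I)}\leq\eps$ with probability at least $1-N^{-D-1}$. Condition on such an $H^{(I)}$. If $d/\|\bm\phi\|_\infty^2\geq C_3\log N$, Lemma \ref{lem:ball} gives the claim.

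Otherwise $d\leq C_3\log N$, and $\phi_x^2\geq\kappa/C_3$ for some $x\in I$. Condition also on the other columns of $H_{I^cI}$. Then $\bm\phi^TY\bm\phi=\theta^2\phi_x^2Q$, where $Q=(\bm a+\bm b)^TB(\bm a+\bm b)$, the vector $\bm a$ is Bernoulli, and $\bm b$ is deterministic. The degree condition implies that $n=\sum_ya_y\geq\kappa d/2$. With $\bm\omega$ as in the proof of Lemma \ref{lem:ball} and $U=N^{-1}\sum_y\cos(\sqrt t\,\omega_y)$,
\[
\E\bigl[\lambda^n\ee^{-tQ/2}\bigr]\leq\E\prod_y\bigl|1-p+p\lambda\ee^{\ii\sqrt t\omega_y}\bigr|\leq\ee^{\lambda^2pd/2}\,\E\ee^{(1-p)\lambda dU}.
\]
We have $0\leq\E U\leq\ee^{-c_0t/2}+\eps/c_0\leq1/\lambda$, and $U$ is Lipschitz in $\bm\omega_0$ with constant $\sqrt{t/K}$. By Gaussian concentration the right-hand side is at most $\exp(\lambda^2pd/2+d+\lambda^2d^2t/2K)\leq\ee^{2d}$. Therefore
\[
\P(Q\leq2d/t,\ n\geq\kappa d/2)\leq\lambda^{-\kappa d/2}\ee^{3d}\leq N^{-D-1}.
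\]
The claim follows with $c_2=\min\{c_1,\kappa/(C_3t)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
\emph{Step 1: entries.} For $I=\{x\}$ we have $|G_{xx}|\leq1/Y$. Take a union bound over $x$ and an $\eta$-net of $\II$, and use \eqref{harnack}. For any fixed $D$, with probability at least $1-N^{-D}$,
\begin{equation}\label{entry}
|G_{xx}(E+\ii C_2\log N/N)|\leq C\qquad\text{for all $E\in\II$ and all $x$ with $\deg x\geq\kappa d$}.
\end{equation}
An eigenvector with eigenvalue $\lambda$ satisfies $u_x^2\leq\eta\im G_{xx}(\lambda+\ii\eta)$. This proves the bound on $\|\bm u\|_\infty$.

\emph{Step 2: blocks.} Apply Lemma \ref{lem:tilt} with exponent $2D+6$, and let $|I|=k=\lfloor c\log N\rfloor$, with $c$ small depending on $c_2$. We claim that $Y\geq c_2/16$ on $\Xi$, outside an event of probability $N^{-D}$.

Define $\tilde Y$ like $Y$, with $H_{I^cI}$ centred. By Hadamard's inequality and the independence of the columns, $\E[\det(1+\tilde Y)\mid H^{(I)}]\leq(1+\ang B)^k$. On $\Xi$, by \eqref{entry} and \eqref{stable}, we may assume $\ang B\leq C$, and then this bound is at most $N$. Since $Y-\tilde Y$ has rank at most two and $\|Y\|\leq CN^2$, interlacing and Markov's inequality give $\det(1+Y)\leq N^{D+7}$ outside probability $O(N^{-D-1})$.

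Suppose that $\bm\phi_0^TY\bm\phi_0<c_2/16$ for a unit vector $\bm\phi_0$. Then $\bm\phi^TY\bm\phi\leq c_2\|\bm\phi\|^2$ on the ellipsoid $\bm\phi_0+\{\bm\psi:\bm\psi^T(1+Y)\bm\psi\leq c_2/16\}$. This ellipsoid fills a fraction $(\sqrt{c_2}/8)^k\det(1+Y)^{-1/2}\geq N^{-D-5}$ of the ball of radius $2$. By Lemma \ref{lem:tilt}, the expectation on $\Xi$ of the fraction of such $\bm\phi$ is at most $N^{-2D-6}$. Markov's inequality proves the claim.

Let $H\bm u=\lambda\bm u$ with $|\lambda-E|\leq\eta$. The vector $G^{(I)}H_{I^cI}\bm u_I=(\lambda-z)G^{(I)}\bm u_{I^c}-\bm u_{I^c}$ has norm at most $3$, so $\bm u_I^TY\bm u_I\leq9\eta$. With a net of energies we get $\|\bm u_I\|^2\leq C\log N/N$ for all eigenvectors with eigenvalue in $\II$. Since $D$ is arbitrary, by Markov's inequality we may assume that the graph has this property for all but a fraction $N^{-2}$ of the $k$-sets $I$.

\emph{Step 3: the profile of $\bm u$.} Let $u_n^*$ be the $n$th largest of the $|u_x|$. For $n\geq\sqrt N$ put $j=\min\{k,\lfloor\log N/\log(2N/n)\rfloor\}\geq1$. A random $k$-set contains $j$ of the $n$ largest entries with probability at least $(n/2N)^j\geq1/N$. Hence $j(u_n^*)^2\leq C\log N/N$, which gives $N(u^*_n)^2\leq C\log(2N/n)$. For $n<\sqrt N$ the same holds by Step 1. Thus $N^{-1}\sum_x\ee^{cNu_x^2}\leq2$.

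Now relabel the vertices by a uniform permutation $\sigma$, which preserves the law of the graph. Let $\bar u$ be the mean entry of $\bm u$. The variables $X_x=\sqrt N(u_{\sigma(x)}-\bar u)$ are centred and uniformly subgaussian. Permutation distributions are negatively associated \cite{JP}, so $\E\ee^{\sum_xs_xX_x}\leq\prod_x\E\ee^{s_xX_x}\leq\ee^{C\|\bm s\|^2}$ whenever all $s_x$ have the same sign. Apply this to the positive and negative parts of $\bm v$. As $\bm v\perp\bm 1$, we obtain $\P_\sigma(N\ang{\bm v,\bm u\circ\sigma}^2>t)\leq4\ee^{-ct}$. By Step 1, each eigenspace concerned has dimension at most $C\log N$, so its unit sphere has a $\frac12$-net of size $N^C$. A union bound concludes.
\end{proof}

\section{Loop equations from a single vertex}\label{sec:loop}

We extend Nevanlinna functions to $\C\setminus\R$ by $s(\bar w)=\overline{s(w)}$.

\begin{theorem}[{Bourgade and Huang \cite[Theorem 1.5]{BH}}]\label{thm:BH}
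Let $s$ be a random Nevanlinna function whose measure is a locally finite point configuration. Suppose that $s(w)$ has all moments, and that for all $n\geq0$ and $w,w_1,\dots,w_n\in\C\setminus\R$,
\begin{equation}\label{loop}
\E\biggl[\bigl(1+s(w)^2+s'(w)\bigr)\prod_{l=1}^ns(w_l)+2\sum_{l=1}^n\partial_{w_l}\frac{s(w)-s(w_l)}{w-w_l}\prod_{i\neq l}s(w_i)\biggr]=0 .
\end{equation}
Then the measure of $s$ has the law $\Sine$.
\end{theorem}

\subsection{A criterion for universality}
Let the energy $E\in\II$ be independent of the graph. It may be deterministic, or have a law that depends on $N$. We assume that $\rho=\rho_E$ is bounded above and below. The graph is either $\mathbb G(N,p)$, in which case we set $\sigma=1$, or $\mathbb G(N,p)$ conditioned on $\deg1=k_N$, in which case $\sigma^2=\theta^2k_N$. Let $\cF_N$ be generated by $E$ and the isomorphism class of the graph.

Let $\lambda_j^\circ,\bm u_j$ be the eigenvalues and orthonormal eigenvectors of $H^{(1)}$. Put
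\[
t_j=N\pi\rho(\lambda^\circ_j-E),\qquad \xi_j=\sqrt N\ang{\bm h,\bm u_j}/\sigma,\qquad f_N=\sigma^2G_{11}.
\]
With $z=E+w/(N\pi\rho)$, define
\[
s_N(w)=\frac{\ang{G(z)}}{\pi\rho},\qquad s_N^\circ(w)=\sum_j\frac1{t_j-w},\qquad g_N(w)=\pi\rho f_N(z),\qquad q_N=-\frac1{g_N}.
\]
The measure of $s_N$ is $\mu^E$. From \eqref{schur} and $\det(H-z)=\det(H^{(1)}-z)/G_{11}$ we get
\begin{equation}\label{bead}
q_N(w)=\frac z{\sigma^2\pi\rho}+\sum_j\frac{\xi_j^2}{t_j-w},\qquad s_N=s_N^\circ+g_Nq_N',\qquad |s_N-s_N^\circ|\leq\frac1{|\im w|}.
\end{equation}

We say that a statement holds \emph{on intermediate scales} if there is $K_N^0\to\infty$ such that it holds at $z=E+\ii K_N/N$ for all integer sequences $K_N\to\infty$ with $K_N\leq K_N^0$. For convergence in probability, this is equivalent to letting first $N\to\infty$ and then $K\to\infty$.

\begin{proposition}\label{prop:crit}
Assume the following.
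\begin{enumerate}[label=(\Alph*)]
\item For a bounded real function $a=a(E)$, on intermediate scales, $\im\ang{G(z)}-\pi\rho$ and $1/f_N(z)+\pi\rho(a+\ii)$ tend to zero in probability.
\item For fixed $L$, the bounded Lipschitz distance between the law of $(\xi_j:|t_j|\leq L)$ given $(E,H^{(1)})$ and the standard Gaussian law tends to zero in probability.
\item There are events $\Omega_N\in\cF_N$ with $\P(\Omega_N)\to1$ such that $\ind{\Omega_N}\im f_N(E+\ii/N)$ is uniformly integrable.
\item There are $\cF_N$-measurable $\alpha_N$ such that $\E[\im g_N(w)\mid\cF_N]-\alpha_N\im s_N(w)\to0$ in probability for every rational $w\in\HH$.
\end{enumerate}
Then $\mu^E\to\Sine$ in law. If $E$ is uniform on a fixed set $\cK$, then \eqref{typical} holds with $\cK$ in place of $\II$.
\end{proposition}

\begin{proof}
The second claim follows from the first. Indeed, if it failed, then along a subsequence the difference in \eqref{typical} would have one sign and modulus at least $c$ on sets $\cK_N$ of measure at least $c$. But conditioning on $E\in\cK_N$ preserves (A)--(D).

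\emph{Step 1: the limit.} By \eqref{harnack}, the convergence in (A) is uniform when $\eta$ varies by a bounded factor. So $\im s_N(\ii K)\to1$ and $q_N(\ii K)-a\to\ii$ in probability, as $N\to\infty$ and then $K\to\infty$. Hence $q_N(\ii)$, $\im s_N(\ii)$ and $1/\im s_N(\ii)$ are tight. By (C) and (D), so is $\alpha_N$. Along a subsequence,
\[
a,\quad \alpha_N,\quad q_N,\quad s_N-\re s_N(\ii),\quad s_N^\circ-\re s_N(\ii),\quad \sum_j\delta_{(t_j,\xi_j)}
\]
converge jointly in law, the functions locally uniformly. We denote the limits by $a,\alpha,q,s,s^\circ$ and again $(t_j,\xi_j)$. Then $\mu^E$ converges to the measure $\mu$ of $s$. By (B), given $a$ and $(t_j)$, the $\xi_j$ are independent standard Gaussians.

At finite $N$ we have the tail bound
\begin{equation}\label{far}
\sum_{|t_j|>L}\frac1{t_j^2}\leq\frac2L\im s_N^\circ(\ii L),\qquad \sum_{|t_j|>L}\frac{\xi_j^2}{t_j^2}\leq\frac2L\im q_N(\ii L).
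\end{equation}
So in the limit $\im s^\circ=\sum_j\im(t_j-w)^{-1}$ and $\im q=\sum_j\xi_j^2\im(t_j-w)^{-1}>0$. An analytic function is determined by its imaginary part up to a real constant. After adding the same random real constant to $s$ and $s^\circ$, we therefore have
\begin{equation}\label{limit}
q(w)=a+s^\circ(w)+\sum_j\frac{\xi_j^2-1}{t_j-w},\qquad g=-\frac1q,\qquad s=s^\circ+gq' .
\end{equation}
The series converges because its terms are conditionally independent and centred, with total variance $2\im s^\circ(w)/\im w$. In particular it tends to zero in probability at $w=\ii K$ as $K\to\infty$. It follows that $s^\circ(\ii K)$ and $s(\ii K)$ tend to $\ii$. This fixes the additive constants, so $s^\circ$ is a function of $(t_j)$ and $s$ is a function of $\mu$.

\emph{Step 2: moments of $g$.} The law of $H^{(1)}$ is not affected by conditioning on $\deg1$. So Theorem \ref{thm:ll} and \eqref{stable} give $\P(\im s^\circ(\ii K)<c)\leq C\ee^{-cK}$. The weights $\beta_j=K\im(t_j-\ii K)^{-1}$ are at most $1$. Hence, given $(t_j)$,
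\[
\E\ee^{-K\im q(\ii K)}=\prod_j(1+2\beta_j)^{-1/2}\leq\ee^{-K\im s^\circ(\ii K)/2}.
\]
Thus $\P(|g(\ii K)|>C)\leq C\ee^{-cK}$. By \eqref{harnack}, $\P(|g(\ii K)|>Ct)\leq C\ee^{-ct}$ for all $K,t\geq1$. So $g$ has all moments, locally uniformly in $w$, and $g(\ii K)\to-1/(a+\ii)$ in $L^1$.

\emph{Step 3: averaging over the vertex.} Let $\cF=\sigma(a,\alpha,\mu)$. By (C) and \eqref{harnack}, $\ind{\Omega_N}\im g_N(w)$ is uniformly integrable, and so is its conditional expectation given $\cF_N$. Test both against a bounded continuous function of $(a,\alpha_N,\mu^E)$. By (D), the limit reads $\E[\im g(w)\mid\cF]=\alpha\im s(w)$. Hence $\E[g\mid\cF]=\alpha s+\alpha'$ for a real $\alpha'$. Letting $w\to\ii\infty$ gives $\alpha\ii+\alpha'=-1/(a+\ii)$, that is,
\begin{equation}\label{condmean}
(1+a^2)\,\E[g(w)\mid\cF]=s(w)-a .
\end{equation}
In particular $s$ has all moments.

\emph{Step 4: integration by parts.} Condition on $a$ and $(t_j)$. Let $P=\prod_ls(w_l)$ and $\mathcal D=\sum_j(t_j-w)^{-1}\xi_j\partial_{\xi_j}$. From \eqref{limit},
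\[
\mathcal Dq(v)=2\,\frac{q(w)-q(v)}{w-v},\qquad \mathcal Dg(w)=2g'(w),\qquad \mathcal Ds(v)=\partial_v\bigl(g(v)\mathcal Dq(v)\bigr).
\]
Since $g(w)g(v)(q(w)-q(v))=g(w)-g(v)$, we obtain $g(w)\mathcal Ds(v)=2\partial_v\frac{g(w)-g(v)}{w-v}$. Now insert \eqref{limit} into $0=(1+q(w)g(w))P$, and use $\E[(\xi_j^2-1)\Phi]=\E[\xi_j\partial_{\xi_j}\Phi]$ with $\Phi=g(w)P$. Summing over $j$ is legitimate: $P$ is conditionally bounded, the series in \eqref{limit} converges in conditional $L^2$, and $g$ and $\sum_j\xi_j^2/(1+t_j^2)$ have all conditional moments. Using $s^\circ g=sg-g'$, we find
\[
\E\biggl[\bigl(1+(a+s(w))g(w)+g'(w)\bigr)P+2\sum_l\partial_{w_l}\frac{g(w)-g(w_l)}{w-w_l}\prod_{i\neq l}s(w_i)\biggm|a,(t_j)\biggr]=0 .
\]
Multiply by $1+a^2$ and take the expectation. The expression is affine in $g$, with $\cF$-measurable coefficients, so \eqref{condmean} applies. As $1+a^2+(s+a)(s-a)=1+s^2$, the result is \eqref{loop}. Theorem \ref{thm:BH} concludes.
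\end{proof}

\subsection{Uniform integrability}
To verify the criterion we need the following property of the unconditioned graph. It says that localized eigenvectors carry no spectral mass near $E$.
\begin{enumerate}
\item[(U)] For some $\Omega_N\in\cF_N$ with $\P(\Omega_N)\to1$, the variables $\ind{\Omega_N}\im G_{11}(z)$ are uniformly integrable, both for $z=E+\ii/N$ and on intermediate scales.
\end{enumerate}
Our proofs of (U) apply equally to $\mathbb G(N-1,p)$, whose normalized adjacency matrix is $(1+O(1/N))H^{(1)}$. By \eqref{harnack}, this factor does not affect uniform integrability. Since $N\sum_{|t_j|\leq L}u_j(y)^2\leq C_L\im G^{(1)}_{yy}(E+\ii/N)$, we obtain the Lindeberg condition
\begin{equation}\label{lindeberg}
\sum_{|t_j|\leq L}\sum_yu_j(y)^2\ind{Nu_j(y)^2>M_N}\to0\quad\text{in probability, for every }M_N\to\infty .
\end{equation}
For a random energy, (U) will follow from conservation of mass.

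\begin{lemma}\label{lem:mass}
Let $E$ be uniform on a compact set $\cK$ of positive measure. Let $f_N$ be Stieltjes transforms of random measures of deterministic finite mass, independent of $E$. Suppose that $\E f_N\to f$ pointwise on $\HH$, and that $\im f$ is bounded on $\cK+\ii(0,1]$. Suppose that on intermediate scales $\im f_N(z)$ converges in law to a variable with mean $\E\im f(E+\ii0)$. Then $\im f_N(z)$ is uniformly integrable, both on intermediate scales and for $z=E+\ii/N$.
\end{lemma}

\begin{proof}
Write $v_\eta=\im f_N(\cdot+\ii\eta)$, and let $\eta=K_N/N$ be an intermediate scale. The singular part of the measure $\nu$ of $f$ is carried by the set where $\im f(E+\ii0)=\infty$. So $\pi\nu(\cK)=\int_\cK\im f(E+\ii0)\,\dd E$. Let $\cK'$ be the $\eta$-neighbourhood of $\cK$. The measures $\E v_\eta(t)\,\dd t$ converge vaguely to $\pi\nu$, and $\cK$ is compact, so $\limsup\E\int_{\cK'}v_\eta\leq\pi\nu(\cK)$. By Fatou's lemma, $\liminf\E\int_\cK v_\eta\ind{v_\eta\leq M_N}\geq\pi\nu(\cK)$ for every $M_N\to\infty$. Hence
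\begin{equation}\label{nomass}
\E\int_{\cK'}v_\eta\ind{v_\eta>M_N}\to0,
\end{equation}
which is the first claim.

Next let $S=\{t\in\cK:v_{1/N}(t)>K_N^2\}$, with $\eta$-neighbourhood $S'$. By \eqref{harnack}, $v_\eta>K_N/3$ on $S'$. The function $v_\eta$ is the convolution of $v_{1/N}$ with a Poisson kernel that has mass at least $1/2$ on $[-\eta,\eta]$. So $\E\int_Sv_{1/N}\leq2\E\int_{S'}v_\eta\to0$ by \eqref{nomass}. Since $K_N$ may diverge arbitrarily slowly, the second claim follows.
\end{proof}

\section{Diverging degree: Proof of Theorem \ref{thm:fixedE}}\label{sec:div}

\subsection{Reduction to uniform integrability}

\begin{proposition}\label{prop:div}
If $d\to\infty$ and (U) and \eqref{lindeberg} hold, then (A)--(D) hold for the unconditioned graph.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:ll}, $G_{11}(z)-m(z)\to0$ in probability whenever $K\to\infty$. Together with (U) and $-1/m(E+\ii0)=E/2+\ii\pi\rho$, this gives (A). Condition (C) is part of (U), and (D) holds because $\E[G_{11}\mid\cF_N]=\ang G$.

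Given $H^{(1)}$, the variables $\xi_j=\theta\sqrt N\sum_yA_{y1}u_j(y)$ have identity covariance. The number of $j$ with $|t_j|\leq L$ is tight by (A). By \eqref{lindeberg} and Lindeberg's theorem, (B) follows once the conditional means vanish. To prove this, take $K=\log N$ and set
\[
X=\frac{d\eta}N\bm 1^TG\bm 1,\qquad \bm\phi=\sqrt d\,\eta\,G\bm 1,\qquad\text{so that}\qquad \frac1N\sum_x\phi_x=\frac X{\sqrt d},\qquad\frac1N\|\bm\phi\|^2=\im X .
\]
The spectral theorem gives $\sum_{|t_j|\leq L}(\E_1\xi_j)^2\leq4\im X^{(1)}$. So it suffices to show that $X^{(1)}\to0$ in probability. We may condition on $E$.

Write $H\bm 1=b\bm 1+\bm r$ with $b=\theta p(N-1)\asymp\sqrt d$. Then $\E r_x^4\leq C$. Using $(b-z)G\bm 1=\bm 1-G\bm r$ twice gives $|X|\leq C(1+\|\bm r\|^2/N)$. Hence $X$, and likewise $X^{(1)}$, is bounded in $L^2$. By symmetry $\E|\phi_1|^2=\E\im X\leq C$. By \eqref{schur},
\[
X-X^{(1)}=\frac{\phi_1^2}{KG_{11}},\qquad \phi_1=G_{11}\Bigl(\sqrt d\,\eta-\frac{X^{(1)}}{\sqrt{1-p}}-\zeta\Bigr),
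\]
where $\zeta=(\bm h-\E\bm h)^T\bm\phi^{(1)}$ satisfies $\E_1\zeta=0$ and $\E_1|\zeta|^2=\im X^{(1)}$. So $X-X^{(1)}\to0$ in probability. Moreover $\phi_1+m(X^{(1)}/\sqrt{1-p}+\zeta)$ tends to zero in probability and is bounded in $L^2$. With $\chi(X)=\bar X/(1+|X|)$, symmetry now gives
\[
\frac{\E[X\chi(X)]}{\sqrt d}=\E[\phi_1\chi(X)]=-\frac m{\sqrt{1-p}}\,\E\frac{|X^{(1)}|^2}{1+|X^{(1)}|}+o(1).
\]
The left-hand side tends to zero, and hence so does $X^{(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical} for $d\to\infty$]
Let $E$ be uniform on $\II$. By Theorem \ref{thm:ll} and Vitali's theorem, Lemma \ref{lem:mass} applies to $f_N=G_{11}$ and $f=m$. This gives (U), and Propositions \ref{prop:div} and \ref{prop:crit} conclude.
\end{proof}

\subsection{Nonzero energies}
As in \cite{ADK}, we use that for $d\geq C\sqrt{\log N}$ no vertex has many atypical neighbours.

\begin{lemma}\label{lem:sqrt}
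Let $\kappa\leq|E|\leq2-\kappa$. There are constants $C_*,\Gamma_1$ such that for $d\geq C_*\sqrt{\log N}$ and $1\leq K\leq N$,
\[
\P(|G_{11}(z)|\geq\Gamma_1+1)\leq C\bigl(\ee^{-cK}+\ee^{-cd}/K\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{tail} we may assume that $K\geq\ee^{cd}$; in particular $d\leq C\log N$. For $\alpha\geq0$ we have $|z+\alpha m|\geq\max\{2c_0\alpha,\kappa-\alpha\}\geq c_3(1+\alpha)$. Put $\Gamma_1=\max\{\Gamma,2/c_3\}$. Choose Lipschitz functions $\varphi_1,\varphi_2$ with
\[
\ind{|\zeta|\geq\Gamma_1+1}\leq\varphi_1(\zeta)\leq\ind{|\zeta|>\Gamma_1},\qquad \ind{|\zeta-m|\geq c_3/4}\leq\varphi_2(\zeta)\leq\ind{|\zeta-m|>c_3/8},
\]
and let $S_i=N^{-1}\sum_x\varphi_i(G_{xx})$. Let $\eps$ be a small constant and $n=\lceil\eps d\rceil$. Symmetry, \eqref{stable} and H\"older's inequality give
\[
\E S_i^n=\E[\varphi_i(G_{11})S_i^{n-1}]\leq\|\E_1\varphi_i(G_{11})\|_n\bigl(\|S_i\|_n+C/K\bigr)^{n-1},
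\]
and therefore
\begin{equation}\label{moment}
\|S_i^{(1)}\|_n\leq\ee\,\|\E_1\varphi_i(G_{11})\|_n+Cn/K .
\end{equation}
The event $\Omega=\{\Theta^{(1)}\leq\eps\}$ fails with probability at most $C\ee^{-cK}$. So \eqref{ball} and \eqref{moment} give $\|S_1^{(1)}\|_n\leq\ee^{-cd}$.

Call $y$ \emph{large} if $|G^{(1)}_{yy}|\geq\Gamma_1+1$, and \emph{atypical} if $|G^{(1)}_{yy}-m|\geq c_3/4$. Call two distinct vertices $y,y'$ \emph{coupled} if neither is large and $|G^{(1)}_{yy'}|>d^{-3}$. By the Ward identity there are at most $Cd^6N^2/K$ coupled pairs. Let $\mathcal A$ be the event that the neighbours of $1$ include a large vertex or a coupled pair. Take a union bound over these vertices and pairs, and use \eqref{ball} conditionally on the corresponding edges. On $\Omega$ this gives
\begin{equation}\label{palm}
\P_1(\mathcal A)\leq dS_1^{(1)}+\frac{Cd^8}K,\qquad \P_1(\mathcal A,\ |G_{11}|>\Gamma)\leq2\ee^{-c_1d}\Bigl(dS_1^{(1)}+\frac{Cd^8}K\Bigr).
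\end{equation}
Outside $\mathcal A$, if $\deg1\leq d^2$, then with $\alpha=\theta^2\deg1$,
\begin{equation}\label{approx}
\Bigl|\frac1{G_{11}}+z+\alpha m\Bigr|\leq\frac\alpha d+\theta^2\sum_{y\sim1,\ y\text{ not large}}|G^{(1)}_{yy}-m| .
\end{equation}
On $\Omega$, by Bernstein's inequality, $|\alpha-1|$ and the last term are at most $3\eps$ outside conditional probability $\ee^{-cd}$. In that case \eqref{approx} implies $\varphi_2(G_{11})=0$. So \eqref{palm} and \eqref{moment} give $\|S_2^{(1)}\|_n\leq\ee^{-cd}$.

Consequently the vertex $1$ has $n$ atypical neighbours, or degree above $d^2$, with probability at most $\E(dS_2^{(1)})^n+\ee^{-d^2}\leq\ee^{-cd^2}$. This is at most $N^{-3}$ if $C_*$ is large. Otherwise the right-hand side of \eqref{approx} is at most $\alpha/d+c_3\alpha/4+C\eps\leq c_3(1+\alpha)/2$, so that $|G_{11}|\leq\Gamma_1$ outside $\mathcal A$. By the second bound in \eqref{palm} and by \eqref{stable},
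\[
\E S_1=\E\varphi_1(G_{11})\leq N^{-3}+C\ee^{-cK}+2\ee^{-c_1d}\bigl(d\,\E S_1+Cd^8/K\bigr).
\]
We absorb $\E S_1$ into the left-hand side, and note that $N^{-3}\leq\ee^{-cd}/K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixedE}(i)]
Choose $\kappa$ as in Lemma \ref{lem:sqrt}. By that lemma, \eqref{harnack} and $|G_{11}|\leq N/K$, for $K,M\geq1$,
\[
\E\Bigl(\frac{|G_{11}(z)|}{\Gamma_1+1}-M\Bigr)_+\leq C\int_M^{\infty}\ind{t\leq N}\Bigl(\ee^{-ct}+\frac{\ee^{-cd}}t\Bigr)\dd t\leq C\ee^{-cM}+C\ee^{-cd}\log N .
\]
The last term tends to zero. So (U) holds, and Propositions \ref{prop:div} and \ref{prop:crit} give the convergence.

For the converse, let $k=\lfloor cE^2\sqrt{\log N}\rfloor$ and choose $p$ such that $E^2Np(1-p)=k$. Then $d\sim c\sqrt{\log N}$, and each component that is a star with $k$ leaves has the eigenvalues $\pm\theta\sqrt k=\pm E$. The number $Z$ of such components satisfies
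\[
\E Z\sim N\frac{d^k}{k!}\ee^{-d(k+1)}=N^{1-c^2E^2+o(1)}\to\infty,\qquad \E Z(Z-1)\leq(1-p)^{-(k+1)^2}(\E Z)^2 .
\]
So $\mu^E$ has an atom at $0$ with probability tending to one, whereas $\Sine$ almost surely has none.
\end{proof}

\subsection{Zero energy}

\begin{proof}[Proof of Theorem \ref{thm:fixedE}(ii)]
If $d-\log N\not\to\infty$, then along a subsequence there is an isolated vertex, and so an atom of $\mu^0$ at $0$, with probability bounded below.

Let $d-\log N\to\infty$. Take $\kappa$ so small that $\P(\mathrm{Bin}(N-3,p)<\kappa d)\leq\ee^{-3d/4}$, and call a vertex \emph{small} if its degree is below $\kappa d$. First moment bounds show the following with probability $1-o(1)$. If $d\geq2\log N$, there is no small vertex. If $d<2\log N$, all degrees lie in $[1,C\log N]$, and no two small vertices are within distance two, the expected number of such pairs being at most $2Nd^2\ee^{-3d/2}$.

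Let $x$ be small and $y\sim x$. Applying $G$ to $(H-z)\bm e_y$ gives
\[
\theta G\bm e_x=\bm e_y+zG\bm e_y-\theta\sum_{v\sim y,\ v\neq x}G\bm e_v .
\]
No vertex on the right is small, and $\eta\|G\bm e_v\|^2=\im G_{vv}$. So \eqref{entry} yields $\im G_{xx}\leq C(\log N)^2$ at $\eta=C_2\log N/N$. By \eqref{harnack}, on an event $\Omega_N\in\cF_N$ of probability $1-o(1)$, we have $\max_x\im G_{xx}(z)\leq C(\log N)^3$ for $1\leq K\leq\log N$. By \eqref{tail},
\[
\E\bigl[\ind{\Omega_N}(\im G_{11})^2\bigr]\leq C+C(\log N)^6\ee^{-cd}\leq C .
\]
This gives (U), and we conclude as before.
\end{proof}

\section{Fixed degree: Proof of Theorem \ref{thm:typical}}\label{sec:fixed}

Now $d\geq d_0(\kappa)$ is fixed. We only use that $Np\to d$, so the results also apply to $\mathbb G(N-1,p)$.

\subsection{The recursion on the tree}
Let $\mathbb T$ be the Galton--Watson tree with root $o$ and $\mathrm{Poisson}(d)$ offspring. We use the following facts from \cite{BL,BLS}. The adjacency operator of $\mathbb T$ is almost surely essentially self-adjoint. Let $\gamma_x(z)$ be the diagonal resolvent entry at $x$ for $d^{-1/2}$ times the adjacency operator of the subtree of descendants of $x$. Writing $y\succ x$ if $y$ is a child of $x$, we have
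\begin{equation}\label{rec}
-\frac1{\gamma_x}=z+\frac1d\sum_{y\succ x}\gamma_y .
\end{equation}
For fixed $z\in\HH$ and $k$, local convergence of the graph implies that $G_{11}(z),\dots,G_{kk}(z)$ converge in law to independent copies of $\gamma_o(z)$. The limiting eigenvalue distribution has Stieltjes transform $m_d=\E\gamma_o$, so $\pi\rho_E=\im m_d(E+\ii0)$.

A \emph{branching field} is a random marking of $\mathbb T$ such that, given the number of children of the root, their marked subtrees are independent copies of the whole marked tree (compare \cite{ABa}). A \emph{solution at} $z\in\II+\ii[0,1]$ is a branching field with marks $\gamma_x\in\HH\cup\R$ that satisfies \eqref{rec} and
\begin{equation}\label{good}
\P(|\gamma_o-m(z)|\leq c_0)\geq3/4 .
\end{equation}
By Theorem \ref{thm:ll}, $\gamma(z)$ is a solution for $0<\eta\leq1$ if $d_0$ is large. In particular $\im m_d\geq c_0/2$ there. For almost every $E$, the boundary values $\gamma_x(E+\ii0)$ exist almost surely and form a solution at $E$.

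Fix a small $\delta>0$, and define the compact set
\[
\cK=\bigl\{E\in\II:\dist\bigl(E,\spec(A_T/\sqrt d)\bigr)\geq\delta8^{-|T|}\text{ for every finite tree }T\bigr\},
\]
where $A_T$ is the adjacency matrix of $T$. There are at most $4^n$ unlabelled trees with $n$ vertices, so $|\II\setminus\cK|\leq4\delta$. It therefore suffices to prove \eqref{typical} on $\cK$. Constants may now depend on $d$ and $\delta$, but $d_0$ will not depend on $\delta$.

\begin{lemma}\label{lem:cluster}
Every solution at $z\in\cK+\ii[0,1]$ satisfies $\E|\gamma_o|^4\leq C$.
\end{lemma}

\begin{proof}
Call $x$ \emph{good} if $|\gamma_x-m|\leq c_0$, and \emph{open} if $\im(-1/\gamma_x)\geq c_0/d$. An open vertex satisfies $|\gamma_x|^2\leq(d/c_0)\im\gamma_x$, and so $|\gamma_x|\leq d/c_0$. By \eqref{rec}, the parent of a good vertex is open.

Suppose that $o$ is not open, and let $T$ be its connected component among the vertices that are not open. No vertex of $T$ has a good child. The expected number of subtrees of $\mathbb T$ with $n$ vertices that contain $o$ is $(nd)^{n-1}/n!\leq(\ee d)^n$. By the Mecke formula, the children outside such a subtree are $\mathrm{Poisson}(nd)$ in number and carry independent copies of the field. By \eqref{good}, none of them is good with probability at most $\ee^{-3nd/4}$. So $T$ is almost surely finite, and the number $k$ of its outside children satisfies
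\begin{equation}\label{clustertail}
\E\bigl[(1+k)^4\ind{|T|=n}\bigr]\leq C(nd)^4\bigl(d\,\ee^{1-3d/4}\bigr)^n .
\end{equation}

Define $\bm\psi\in\C^T$ by $\psi_o=\gamma_o$ and $\psi_y=-d^{-1/2}\gamma_y\psi_x$ for $y\succ x$. Let $\Sigma$ be the diagonal matrix with $\Sigma_x=d^{-1}\sum_{y\succ x,\,y\notin T}\gamma_y$. By \eqref{rec},
\[
(A_T/\sqrt d-z-\Sigma)\bm\psi=\bm e_o .
\]
Pairing with $\bm\psi$ and taking imaginary parts gives $\sum_x\im\Sigma_x|\psi_x|^2\leq\im\gamma_o$. The outside children are open, so the Cauchy--Schwarz inequality gives $|\Sigma_x|^2\leq(k/c_0)\im\Sigma_x$. Hence $\|\Sigma\bm\psi\|^2\leq k|\gamma_o|/c_0$. Since $E\in\cK$,
\[
\delta8^{-|T|}|\gamma_o|\leq\|(A_T/\sqrt d-z)\bm\psi\|\leq1+\sqrt{k|\gamma_o|/c_0}.
\]
Thus $|\gamma_o|\leq C(1+k)8^{2|T|}$. By \eqref{clustertail}, the fourth moment is bounded once $8^8d\,\ee^{1-3d/4}<1$.
\end{proof}

In particular $m_d$ is bounded on $\cK+\ii(0,1]$, and $m_d(E+\ii0)=\E\gamma_o(E+\ii0)$ for almost every $E\in\cK$.

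\begin{lemma}\label{lem:rigid}
Let $(\gamma,\tilde\gamma,\phi)$ be a branching field such that $\gamma$ and $\tilde\gamma$ are solutions at $E\in\cK$, and $\E|\phi_o|^4<\infty$.
\begin{enumerate}[label=(\roman*)]
\item If $\phi_x=\gamma_x\tilde\gamma_x\,d^{-1}\sum_{y\succ x}\phi_y$, then $\phi=0$.
\item If $\phi_x=|\gamma_x|^2d^{-1}\sum_{y\succ x}\phi_y$ and $0\leq\phi\leq\im\gamma$, then $\phi=b\im\gamma$ for a constant $b\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii) take $\tilde\gamma=\gamma$. For nonnegative marks $f,g$ define
\[
(\mathcal Sf)_x=\frac{|\gamma_x\tilde\gamma_x|}d\sum_{y\succ x}f_y,\qquad [f,g]=\E\frac{f_o\,g_o'}{|1-\gamma_o\gamma_o'/d|\,|1-\tilde\gamma_o\tilde\gamma_o'/d|},
\]
where primes denote an independent copy of the field. The form $[\cdot,\cdot]$ is symmetric. Attaching the copy as a further child of $o$ turns $\gamma_o$ into $\gamma_o/(1-\gamma_o\gamma_o'/d)$, and likewise for $\tilde\gamma_o$. So the Mecke formula gives
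\begin{equation}\label{mecke}
[\mathcal Sf,g]=\frac1{d^2}\E\biggl[|\gamma_o\tilde\gamma_o|\sum_{y,y'\succ o,\ y\neq y'}f_yg_{y'}\biggr]=[f,\mathcal Sg].
\end{equation}
Let $\beta=(\im\gamma\,\im\tilde\gamma)^{1/2}$, which is positive with positive probability by \eqref{good}. Since $\im\gamma_x=|\gamma_x|^2d^{-1}\sum_{y\succ x}\im\gamma_y$, the Cauchy--Schwarz inequality gives $\mathcal S\beta\leq\beta$. On the other hand $|\phi|\leq\mathcal S|\phi|$. Hence
\[
[|\phi|,\beta]\leq[\mathcal S|\phi|,\beta]=[|\phi|,\mathcal S\beta]\leq[|\phi|,\beta].
\]
These quantities are finite by \eqref{mecke}, H\"older's inequality and Lemma \ref{lem:cluster}. It follows that $|\phi|=\mathcal S|\phi|$, that is, $|\sum_{y\succ o}\phi_y|=\sum_{y\succ o}|\phi_y|$ almost surely. The children are independent, so all nonzero values of $\phi$ lie on one deterministic ray from the origin.

In (i), suppose that $\phi\neq0$. With positive probability the root has a good child and a child with $\phi_y\neq0$. Then $\phi_o$ and $\sum_{y\succ o}\phi_y$ are nonzero and lie on the same ray, so $\gamma_o\tilde\gamma_o>0$. This contradicts $\im\gamma_o>0$ and $\im\tilde\gamma_o\geq0$.

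In (ii), the argument applies to $\phi-b\im\gamma$ for every real $b$. Each of these variables has a deterministic sign, so $\phi/\im\gamma$ is constant on $\{\im\gamma>0\}$.
\end{proof}

\subsection{From the tree to the graph}
From now on $E$ is uniform on $\cK$. Let $D$ be either the identity or the diagonal projection onto the vertices of a fixed degree $k$. Let $\nu_N$ be the empirical distribution of the triples
\[
X_x=(G_{xx},Y_x,Z_x),\qquad Y_x=\eta(GDG^*)_{xx},\qquad Z_x=\eta(GDG)_{xx}.
\]
By the Ward identity, $|Z_x|\leq Y_x\leq\im G_{xx}$.

\begin{proposition}\label{prop:limit}
Let $\eta\to0$ and $K\to\infty$. Then $(E,\nu_N)$ is tight. In every subsequential limit $(E,\nu)$, almost surely, $\nu$ is the law of $(\gamma_o(E+\ii0),\,b\im\gamma_o(E+\ii0),\,0)$ for some $b\in[0,1]$.
\end{proposition}

\begin{proof}
The Stieltjes transform $f$ of a probability measure obeys the weak type bound $|\{E:|f(E+\ii\eta)|>t\}|\leq C/t$ \cite{Loo}. So $X_1$ and $\nu_N$ are tight.

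Define $D^{(1)}$, $X_y^{(1)}$ and $\nu_N^{(1)}$ from the graph without the vertex $1$. Removing this vertex changes each of $G$, $\eta GDG^*$ and $\eta GDG$ by a matrix of rank at most $\deg1+3$ and norm at most $2/\eta$. Hence $N^{-1}\sum_y|X_y-X_y^{(1)}|\leq C(\deg1+3)/K\to0$ in probability. So $\nu_N^{(1)}$ and $\nu_N$ have the same limit.

Let $M$ be any of these three matrices, for the graph without the vertex $1$. Then $N^{-1}\sum_{y'}|M_{yy'}|^2\leq\im G^{(1)}_{yy}/K$. The neighbours of $1$ are independent of $M$, so the entries of $M$ between distinct neighbours tend to zero in probability. By \eqref{schur}, the entries $G_{1v}$ with $v=1$ or $v\sim1$ are tight. As $\eta\to0$, we may therefore replace $D$ by $D^{(1)}$ in $Y_1=\eta\sum_vD_{vv}|G_{1v}|^2$ and $Z_1=\eta\sum_vD_{vv}G_{1v}^2$. Up to errors that vanish in probability, \eqref{schur} now gives
\begin{equation}\label{triple}
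-\frac1{G_{11}}=E+\frac1d\sum_{y\sim1}G^{(1)}_{yy},\qquad Y_1=\frac{|G_{11}|^2}d\sum_{y\sim1}Y_y^{(1)},\qquad Z_1=\frac{G_{11}^2}d\sum_{y\sim1}Z^{(1)}_y .
\end{equation}

Pass to a joint limit and condition on $(E,\nu)$. By symmetry $X_1$ has law $\nu$. By independence $(X_y^{(1)})_{y\sim1}$ is a Poisson process with intensity $d\cdot\nu$. So $\nu$ is a fixed point of the recursion \eqref{triple}. By Kolmogorov's extension theorem there is a branching field $(\tilde\gamma,Y,Z)$ with marginal $\nu$ that satisfies this recursion. Theorem \ref{thm:ll} shows that $\tilde\gamma$ satisfies \eqref{good}.

On the same tree consider $\gamma=\gamma(E+\ii0)$. By \eqref{rec}, $\gamma-\tilde\gamma$ satisfies the equation in Lemma \ref{lem:rigid}(i), and it has a fourth moment by Lemma \ref{lem:cluster}. So $\tilde\gamma=\gamma$. Lemma \ref{lem:rigid} then gives $Z=0$ and $Y=b\im\gamma$.
\end{proof}

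Thus Lemma \ref{lem:mass} applies to $f_N=G_{11}$ and $f=m_d$. We obtain (U), with $\Omega_N$ the whole space, and hence \eqref{lindeberg}. By uniform integrability we may pass to the limit in averages dominated by $\im G_{xx}$. With $b_N=\sum_xY_x/\sum_x\im G_{xx}$, this gives, in probability on intermediate scales,
\begin{equation}\label{averages}
\im\ang G-\pi\rho_E\to0,\qquad \frac1N\sum_x\bigl(|Y_x-b_N\im G_{xx}|+|Z_x|\bigr)\to0 .
\end{equation}

\begin{lemma}[Quantum ergodicity]\label{lem:QE}
Let $D$ be the projection onto the vertices of a fixed degree $k$. There are $\cF_N$-measurable $b_N'$ such that for every $w\in\HH$ and $z=E+w/(N\pi\rho_E)$, we have $\ang{(D-b_N')\im G(z)}\to0$ in probability.
\end{lemma}

\begin{proof}
First let $z$ be on an intermediate scale, and put $\mathring D=D-b_N$. Apply \eqref{averages} to $D$ and to the identity. It shows that the diagonal entries of $\eta G\mathring DG^*$ and $\eta G\mathring DG$ have average modulus $o(1)$. Since $G^*=\bar G$, the same is true of $\eta(\im G)\mathring D(\im G)$. So $\eta\ang{(\mathring D\im G)^2}\to0$ in probability.

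Let $\lambda_i$ be the eigenvalues of $H$. Choose an eigenbasis that diagonalizes the compression of $D$ to each eigenspace, and let $D_i\in[0,1]$ be the diagonal entries of $D$ in this basis. Define the $\cF_N$-measurable quantity
\[
W(E,r)=\min_{b\in[0,1]}\sum_{|\lambda_i-E|\leq r}(D_i-b)^2 .
\]
In the eigenbasis, $\ang{(\mathring D\im G)^2}$ is a double sum of nonnegative terms. Keeping only diagonal terms gives $W(E,\eta)/K\leq4\eta\ang{(\mathring D\im G)^2}$. Hence, for fixed $L$,
\[
\frac1\eta\int_{-\eta/2}^{\eta/2}W(E+t,L/N)\,\dd t\leq\frac{2L}KW(E,\eta)\to0
\]
in probability. The law of $E+t$ tends to that of $E$ in total variation as $t\to0$, and $E$ is independent of the graph. So $W(E,L/N)\to0$ in probability. This remains true for some $L=L_N\to\infty$. Let $b_N'$ be the smallest corresponding minimizer.

Now take $z=E+w/(N\pi\rho_E)$. The eigenvalues within $L_N/N$ of $E$ contribute at most $W(E,L_N/N)^{1/2}\im\ang{G(z)}$ to $|\ang{(D-b_N')\im G(z)}|$, and $\im\ang{G(z)}$ is tight. As in \eqref{far}, the others contribute at most $(C/L)\im\ang{G(E+\ii L/N)}$ for any large fixed $L$. This is small by \eqref{averages}.
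\end{proof}

\subsection{A vertex of large degree}

\begin{proof}[Proof of Theorem \ref{thm:typical} for fixed $d$]
Let $\P^k=\P(\,\cdot\mid\deg1=k)$ and $\sigma^2=\theta^2k$. Put
\[
Q_N(z)=\sigma^{-2}\bm h^TG^{(1)}(z)\bm h,\qquad\text{so that}\qquad f_N=-\frac1{z/\sigma^2+Q_N}.
\]

\emph{Step 1: choice of $k_N$.} First fix $k$, and let $D$ be as in Lemma \ref{lem:QE}. On $\cF_N$, the density of $\P^k$ with respect to $\P$ is $\ang D/\E\ang D$. It tends to $1$ in $L^1$, because $\ang D\to\ee^{-d}d^k/k!$ in probability. Under $\P^k$ and given $\cF_N$, the vertex $1$ is uniform among the vertices of degree $k$. So $\E^k[\im G_{11}\mid\cF_N]=\ang{D\im G}/\ang D$, and Lemma \ref{lem:QE} gives (D).

For fixed $z\in\HH$, the off-diagonal terms of $Q_N(z)$ vanish by the Ward identity. So $Q_N(z)$ converges in law to the average $\bar\gamma_k$ of $k$ independent copies of $\gamma_o(z)$, and $\E^kf_N(z)\to-\E(zd/k+\bar\gamma_k)^{-1}$. As $k\to\infty$, the average $\bar\gamma_k$ tends to $m_d(z)$ and the last expression tends to $-1/m_d(z)$. Indeed, the integrand is bounded by $k/(d\im z)$, and by Hoeffding's inequality $\im\bar\gamma_k\geq\frac12\im m_d(z)$ outside probability $\ee^{-ck}$.

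By a diagonal argument we choose $k=k_N\to\infty$, with $k_N\leq\log N$, so slowly that under $\P^{k_N}$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item The total variation distance to $\P$ on $\cF_N$ tends to zero.
\item Condition (D) is satisfied.
\item $Q_N(z)\to m_d(z)$ in probability and $\E f_N(z)\to-1/m_d(z)$ for rational $z\in\HH$, and hence by \eqref{harnack} for all $z\in\HH$.
\end{enumerate}
We work under $\P^{k_N}$ from now on. By (a) and Proposition \ref{prop:crit}, it remains to verify (A), (B) and (C). The first half of (A) follows from (a) and \eqref{averages}.

\emph{Step 2: condition (B).} We have $\xi_j=k^{-1/2}\sum_{y\sim1}\sqrt Nu_j(y)$. Up to an error $k^2/N$ in total variation, the neighbours $y$ are independent and uniform. The summands then have second moment matrix $\frac N{N-1}$ times the identity. The conditional means satisfy $\sum_j(\E_1\xi_j)^2\leq2k$ and do not depend on $E$. Averaging over $E$ therefore gives $\E\sum_{|t_j|\leq L}(\E_1\xi_j)^2\leq CkL/N\to0$. The number of such $j$ is tight. So (B) follows from \eqref{lindeberg} and Lindeberg's theorem.

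\emph{Step 3: condition (A).} Let $z=E+\ii K/N$ with $K$ fixed, and let $w=\ii\pi\rho K$. Then
\[
\frac{\im Q_N(z)}{\pi\rho}\geq\sum_{|t_j|\leq L}\xi_j^2\im\frac1{t_j-w}.
\]
By (B) we may replace the $\xi_j$ by independent Gaussians. The sum then has conditional variance at most $C\im s_N^\circ(w)/K$. By \eqref{far}, its conditional mean is at least $\im s_N^\circ(w)-CK\im s_N^\circ(\ii L)/L$. Let $N$, $L$ and $K$ tend to infinity, in this order. By the first half of (A),
\begin{equation}\label{lower}
\bigl(\im m_d(E+\ii0)-\im Q_N(z)\bigr)_+\to0\quad\text{in probability on intermediate scales}.
\end{equation}

Analyticity upgrades this lower bound to convergence. For $t>0$ consider the bounded analytic functions $\Phi_N=\ee^{\ii tQ_N(\cdot+\ii\eta)}$ and $\Phi=\ee^{\ii tm_d}$. By (c) and \eqref{harnack}, $\E\Phi_N\to\Phi$ on $\HH$. The Poisson kernels span a dense subspace of $L^1(\R)$, so the boundary values converge weak-$*$ in $L^\infty(\R)$. Testing against $\ind\cK\bar\Phi$ gives
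\[
\E|\Phi_N(E)-\Phi(E)|^2=\E|\Phi_N(E)|^2-\E|\Phi(E)|^2+o(1),
\]
and the right-hand side is at most $o(1)$ by \eqref{lower}. Hence $\zeta_N=Q_N(z)-m_d(E+\ii0)$, whose imaginary part is bounded below, satisfies $\E\int_0^1|\ee^{\ii t\zeta_N}-1|\,\dd t\to0$. This forces $\zeta_N\to0$ in probability. Since $\sigma\to\infty$, we obtain (A) with $a=\re m_d(E+\ii0)/(\pi\rho_E)$, which is bounded by Lemma \ref{lem:cluster}.

\emph{Step 4: condition (C).} The function $f=-1/m_d$ is bounded by $2/c_0$ on $\cK+\ii(0,1]$. By (c) and Step 3, Lemma \ref{lem:mass} applies to $f_N$ and $f$. This gives (C).

Thus \eqref{typical} holds on $\cK$. Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
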